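\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\zb}{\bar z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\title{\bf The structure of Willmore tori in $\SSS^{n+2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Willmore torus in a sphere of any dimension is algebro-geometric: its spectral curve has finite genus, and it is determined by a Weierstrass type formula involving a matrix Laurent polynomial and finitely many elliptic functions. This was known in $\SSS^3$ and $\SSS^4$. We then divide Willmore tori into three classes: tori of finite uniton number, iterated adjoint transforms of surfaces of finite type, and a mixed class. Explicit tori in $\SSS^5$ show that the mixed class cannot be reduced to the other two by adjoint transforms. We also show that every harmonic torus in $U(m)$ comes from one of finite type by adding finitely many unitons.
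\end{abstract}
\maketitle

\section{Introduction}

The conformal Gauss map of a Willmore surface in $\SSS^{n+2}$ is harmonic \cite{Bryant,Ejiri}, so the surface carries a family of flat connections $\nabla_\lambda$, $\lambda\in\C^*$. C.~Wang and P.~Wang \cite{WW} used dressing actions on this family to deform minimal surfaces in $\SSS^{n+2}$ into minimal surfaces in $\hh^{n+2}$. Their deformations are local in general, and global for isotropic surfaces in $\SSS^4$, where $\nabla_\lambda$ has no monodromy. To describe closed Willmore surfaces beyond that case, one has to control the monodromy.

Willmore two-spheres have now been classified in all codimensions by Ma, Pedit and Wang \cite{MPW}. Among tori, the minimizer is known in all codimensions by Ni and Wang \cite{NW}. The general Willmore torus has been described in $\SSS^3$ by Schmidt \cite{Schmidt} and in $\SSS^4$ by Bohle \cite{Bohle}: it has a spectral curve of finite genus, or is isotropic, or is minimal in $\R^4$. These proofs use Dirac operators and quaternions, which are special to low codimension. The general theory of harmonic tori \cite{BFPP,BP}, which grew out of \cite{Hitchin,PS}, requires a semisimple Higgs field, while that of a conformal Gauss map is nilpotent. Burstall \cite{Burstall} removed this requirement for harmonic tori in spheres and complex projective spaces; see \cite{Udagawa,Pacheco} for some other targets.

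In this paper we treat all codimensions, with no assumption on umbilic points or isotropy. Let $M=\C/\Pi$ be a torus with Weierstrass function $\sigma$, and let $\Phi(z,\lambda)$ be the extended solution, defined by $\nabla_\lambda=\Phi^{-1}\circ\dd\circ\Phi$ and $\Phi(0,\lambda)=I$.

\begin{theorem}\label{intro1} (See Theorem \ref{thm-alg}) Let $y:M\to\SSS^{n+2}$ be a Willmore torus.
\begin{enumerate}
\item The spectral curve of $y$ has finite genus.
\item There are a matrix Laurent polynomial $\xi(\lambda)$, a finite dimensional subquotient $Q$ of $\C^{n+4}((\lambda))$, an endomorphism $B$ of $Q$, and a holomorphic map $U$ from $M$ to a Grassmannian of $Q$, such that $e^{-z\xi}\Phi$ is meromorphic at $\lambda=0$ and
\[
e^{-z\xi}\,\Phi\cdot\C^{n+4}[[\lambda]]=e^{c_1zB}\,\sigma(z+c_2B)\,U(z)\quad\text{in }Q
\]
outside a discrete set. Here $c_1,c_2$ depend only on $\Pi$. These data determine $\Phi$.
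\end{enumerate}
\end{theorem}

The exponential factor is that of the solutions of \emph{finite type}, which come from commuting ordinary differential equations. The curve $U$ is the datum of the solutions of \emph{finite uniton number} (Definition \ref{def-ft}). The next theorem describes how the two combine, in terms of Ma's adjoint transforms \cite{Ma}.

\begin{theorem}\label{intro2} (See Theorems \ref{thm-class} and \ref{thm-ft}) Every Willmore torus $y$ in $\SSS^{n+2}$ has an invariant $\delta\in\{0,1,2\}$ with the following properties.
\begin{enumerate}
\item $\delta=0$ if and only if $y$ has finite uniton number.
\item If $\delta=2$, then $y$ is an iterated adjoint transform of a Willmore surface of finite type.
\item If $\delta=1$, then $y$ is an iterated adjoint transform of a member of a split pair.
\end{enumerate}
Moreover, $y$ itself is of finite type if it is S-Willmore with $\delta>0$, or if its holomorphic $6$-form does not vanish.
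\end{theorem}

Roughly speaking, an adjoint pair is \emph{split} if near $\lambda=0$ its flat connections are the sum of two families of the kind belonging to minimal surfaces in space forms, one a vacuum and the other of finite uniton number (Definition \ref{def-split}). The model couples a minimal surface in a hyperbolic space with one in a sphere.

\begin{example} (of Proposition \ref{prop-ex}) Let $x:M\to\SSS^3$ be the Clifford torus, and let $w$ be a non-constant elliptic function with no critical value on the unit circle. Then
\[
y=\frac{1}{1+|w|^2}\left(2w,\ (1-|w|^2)x\right):M\to\SSS^5\subset\C\times\R^4
\]
is a Willmore immersion. Neither $y$ nor any iterated adjoint transform of it is of finite type or of finite uniton number.
\end{example}

The proof of Theorem \ref{intro1} also applies to constrained Willmore tori and to harmonic tori in any matrix group. It gives in particular:

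\begin{theorem}\label{intro3} (See Section 6) Every harmonic map from a two-torus to $U(m)$ is obtained from a harmonic torus of finite type by adding finitely many unitons.
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item These are structure theorems. We do not determine which data satisfy the closing conditions. The adjoint transforms in Theorem \ref{intro2} are immersions of open dense subsets of $M$.
\item The main step is a semistable reduction at $\lambda=0$. This idea is due to Langton \cite{Langton}, and to Simpson \cite{Simpson} for connections; for unitons compare Valli \cite{Valli}. We use Segal's Grassmannian model \cite{Segal}. Constant coefficient forms of semistable families on an elliptic curve appear, for instance, in \cite{Mochizuki}. For tori of semisimple finite type, the relation with vacuum solutions is due to Burstall and Pedit \cite{BP}. Tori of mixed type in $\hh P^n$ were found by Pacheco \cite{Pacheco}.
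\end{enumerate}
\end{remark}

Section 2 collects the facts we need on Willmore surfaces and on bundles over a torus. Section 3 treats arbitrary loops of flat connections and proves Theorem \ref{intro1}. Theorem \ref{intro2} is proved in Section 4, and the examples are in Section 5. Section 6 concerns harmonic and constrained Willmore tori. An appendix contains the proof of a degree bound.

\section{Surface theory of Willmore surfaces and bundles over a torus}

Throughout, $M=\C/\Pi$ has the coordinate $z$. Real bundles and inner products are complexified without change of notation, the latter bilinearly.

\subsection{Willmore surfaces in $\SSS^{n+2}$}

We follow \cite{BPP}. Let $y$ be a conformal immersion of an open subset of $M$ into $\SSS^{n+2}$. Let $Y$ be its lift to the light cone of $\R^{n+4}_1$ with $\la Y_z,Y_{\zb}\ra=\frac12$. The conformal Gauss map is the bundle $V=\mathrm{Span}\{Y,Y_z,Y_{\zb},Y_{z\zb}\}$. Let $N\in V$ be the null vector with $\la N,Y\ra=-1$ and $\la N,\dd Y\ra=0$. For sections $\psi$ of $V^\perp$ we have
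\begin{equation}\label{eq-str}
\begin{aligned}
Y_{zz}&=-\tfrac s2Y+\kappa, & N_z&=-2\la\kappa,\bar\kappa\ra Y_z-sY_{\zb}+2D_{\zb}\kappa,\\
Y_{z\zb}&=-\la\kappa,\bar\kappa\ra Y+\tfrac12N,\quad & \psi_z&=D_z\psi+2\la\psi,D_{\zb}\kappa\ra Y-2\la\psi,\kappa\ra Y_{\zb},
\end{aligned}
\end{equation}
where $\kappa\in V^\perp$ and $D$ is the normal connection.

For a non-degenerate subbundle $S$ of the trivial bundle $\R^{n+4}_1$, write $\dd=D^S+\beta$, where $D^S$ preserves $S$ and $S^\perp$ and $\beta$ interchanges them. Set
\[
\nabla^S_\lambda=D^S+\lambda^{-1}\beta_z\,\dd z+\lambda\beta_{\zb}\,\dd\zb .
\]
The map $S$ is harmonic if and only if all $\nabla^S_\lambda$ are flat, and $y$ is Willmore if and only if $V$ is harmonic \cite{Bryant,Ejiri}. We write $\nabla_\lambda=\nabla^V_\lambda$. A Willmore surface is \emph{S-Willmore} if $\kappa\wedge D_{\zb}\kappa\equiv0$. Its $6$-form is $\Theta\,\dd z^6$, with
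\[
\Theta=\la\kappa,D_{\zb}\kappa\ra^2-\la\kappa,\kappa\ra\la D_{\zb}\kappa,D_{\zb}\kappa\ra .
\]

\begin{definition}\label{def-ft}
A \emph{polynomial Killing field} is a Laurent polynomial in $\lambda$, whose coefficients are matrix functions on the surface, which is $\nabla_\lambda$-parallel for all $\lambda$. The surface is of \emph{finite type} if it has one of the form $\zeta=\lambda^{-1}\beta_z+O(1)$ at $\lambda=0$. It has \emph{finite uniton number} if $\Phi$, defined on the universal cover, is a Laurent polynomial in $\lambda$ of bounded degree.
\end{definition}

This is finite type in the sense of \cite{BFPP}. Indeed, we may replace $\zeta$ by its skew-symmetric twisted part. For large odd $d$, the sum $\xi$ of $\lambda^{1-d}\zeta$ and its conjugate on $|\lambda|=1$ has lowest term $\lambda^{-d}\beta_z$. So it solves the finite dimensional autonomous system
\[
\dd\xi=[\xi,\ (\lambda^{-1}-1)\xi_{-d}\,\dd z+(\lambda-1)\overline{\xi_{-d}}\,\dd\zb].
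\]

\subsection{Adjoint transforms}

For a complex function $\mu$ set
\begin{gather*}
Z=Y_z+\tfrac\mu2Y,\qquad \hat Y=N+\bar\mu Y_z+\mu Y_{\zb}+\tfrac12|\mu|^2Y,\\
\eta=D_{\zb}\kappa+\tfrac{\bar\mu}2\kappa,\qquad\rho=\bar\mu_z-2\la\kappa,\bar\kappa\ra,\qquad\theta=\mu_z-\tfrac12\mu^2-s .
\end{gather*}
The plane $L=\mathrm{Span}\{Y,\hat Y\}$ is orthogonal to $Z$, and \eqref{eq-str} becomes
\begin{equation}\label{eq-adj}
\begin{gathered}
Y_z=-\tfrac\mu2Y+Z,\qquad \hat Y_z=\tfrac\mu2\hat Y+\rho Z+\theta\bar Z+2\eta,\\
Z_z=\tfrac\mu2Z+\tfrac\theta2Y+\kappa,\qquad \bar Z_z=-\tfrac\mu2\bar Z+\tfrac\rho2Y+\tfrac12\hat Y,\\
\psi_z=D_z\psi+2\la\psi,\eta\ra Y-2\la\psi,\kappa\ra\bar Z .
\end{gathered}
\end{equation}
If $y$ is Willmore and $\theta=\la\eta,\eta\ra=0$, then $\hat y=[\hat Y]$ is called an \emph{adjoint transform} of $y$.

\begin{theorem}\label{thm-Ma} \cite{Ma} Where $\hat y$ is immersed, it is a conformal Willmore immersion, and $y$ is an adjoint transform of $\hat y$.
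\end{theorem}

The next lemma is a form of the harmonicity of $L$, due to H\'elein \cite{Helein} and Ma \cite{Ma}. It does not assume that $y$ is Willmore.

\begin{lemma}\label{lem-G}
Let $\theta=0$. Let $G$ act by $\lambda^{-1}$ on $Z$, by $\lambda$ on $\bar Z$, and trivially on $L\oplus V^\perp$. Then $G\circ\nabla^V_\lambda=\nabla^L_\lambda\circ G$.
\end{lemma}
\begin{proof}
The $z$-derivatives for $\nabla^V_\lambda$ come from \eqref{eq-adj} by multiplying the four terms containing $\kappa$ or $\eta$ by $\lambda^{-1}$. For $\nabla^L_\lambda$, this factor goes instead with $Z$ in $Y_z$, with $\rho Z+2\eta$ in $\hat Y_z$, with $\frac\rho2Y+\frac12\hat Y$ in $\bar Z_z$, and with $2\la\psi,\eta\ra Y$ in $\psi_z$. Substitution gives the $\dd z$-part of the identity. The $\dd\zb$-part is its conjugate on $|\lambda|=1$.
\end{proof}

\subsection{Holomorphic bundles over a torus}

In this paper \emph{semistable} means of degree zero and without subbundles of positive degree. Let $\Pi^\vee$ be the discrete group of eigenvalues of $\partial_{\zb}$ on functions on $M$. A set of numbers is \emph{non-resonant} if no two of them differ by a non-zero element of $\Pi^\vee$. We use the following standard facts.
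\begin{enumerate}
\item[(B1)] Semistability passes to extensions, to subbundles of degree zero, and to kernels of maps between semistable bundles.
\item[(B2)] If $E$ has degree zero and is not semistable, its maximal destabilizing subbundle $F$ has $\deg F>0$ and $\mathrm{Hom}(F,E/F)=0$. A bundle with a holomorphic connection has degree zero, and is semistable because the connection would preserve $F$.
\item[(B3)] (Atiyah \cite{Atiyah}) A semistable bundle has a smooth frame in which $\bar\partial=\partial_{\zb}+B_0$, with $B_0$ a constant Jordan matrix. The eigenvalue of each block may be shifted by any element of $\Pi^\vee$.
\item[(B4)] If the eigenvalues of constant matrices $B$, $B'$ together are non-resonant, every solution of $X_{\zb}+BX-XB'=0$ on $M$ is constant. This is seen from Fourier series.
\end{enumerate}
Sums, intersections, images and kernels of holomorphic bundles are formed at generic points and then extended, as subbundles, over the finitely many remaining points. Inclusions which hold generically hold everywhere by continuity.

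\section{Loops of flat connections on a torus}

A \emph{loop of flat connections} is a family $\nabla=\dd+a\,\dd z+b\,\dd\zb$ on $M\times\C^m$, flat for all $t\in\C^*$, where $a$ is a polynomial in $t^{-1}$ and $b$ is a polynomial in $t$, both with smooth coefficients. The operators $\partial=\partial_z+a$ and $\bar\partial=\partial_{\zb}+b$ commute. We define $\Phi$ on $\C\times\C^*$ by $\nabla=\Phi^{-1}\circ\dd\circ\Phi$ and $\Phi(0,t)=I$.

\subsection{Lattices}

Set $\Lambda_0=\C^m[[t]]$. The operator $\bar\partial$ makes each $t^{-k}\Lambda_0/t^k\Lambda_0$ a holomorphic bundle over $M$.

\begin{definition}
A \emph{lattice} is a family $\Lambda$ of $\C[[t]]$-submodules $\Lambda_z\subset\C^m((t))$, $z\in M$, such that for some $k$ we have $t^k\Lambda_0\subset\Lambda\subset t^{-k}\Lambda_0$ and $\Lambda/t^k\Lambda_0$ is a holomorphic subbundle. We set $\deg\Lambda=\deg(\Lambda/t^k\Lambda_0)$.
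\end{definition}

The degree is independent of $k$, and $\deg t\Lambda=\deg\Lambda$. If $\Lambda\subset\Lambda'$, then $\deg\Lambda'-\deg\Lambda=\deg(\Lambda'/\Lambda)$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem-bound}
The degrees of all lattices are bounded above.
\end{lemma}

Call a lattice \emph{maximal} if it has the largest possible degree. Then
\begin{equation}\label{eq-max}
\Lambda\text{ is maximal}\iff\Lambda/t\Lambda\text{ is semistable}.
\end{equation}
Indeed, the preimage of a subbundle of $\Lambda/t\Lambda$ of positive degree is a lattice of larger degree. Conversely, if $\Lambda/t\Lambda$ is semistable, so is $t^{-k}\Lambda/t^k\Lambda$, and any other lattice defines a subbundle of it for large $k$.

\subsection{Reduction to constant coefficients}

\begin{theorem}\label{thm-normal}
Let $\Lambda$ be a maximal lattice. There is a smooth map $g:M\times\{0<|t|<\varepsilon\}\to GL(m,\C)$, holomorphic in $t$, such that $g^{\pm1}$ have poles of bounded order at $t=0$, $g\Lambda_0=\Lambda$, and
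\[
g^{-1}\circ\nabla\circ g=\dd+A(t)\,\dd z+B(t)\,\dd\zb,\qquad[A,B]=0 .
\]
Here $A$ is meromorphic and $B$ is holomorphic at $t=0$. In this gauge:
\begin{enumerate}
\item for $0<|t|<\varepsilon$, the parallel endomorphisms are the constant matrices commuting with $A(t)$ and $B(t)$;
\item a lattice is maximal if and only if it is independent of $z$.
\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{eq-max} and (B3), $\Lambda/t\Lambda$ has a frame in which $\bar\partial=\partial_{\zb}+B_0$, where $B_0$ has non-resonant eigenvalues. Lift this frame to smooth sections of $\Lambda$ which are Laurent polynomials in $t$. By Nakayama's lemma they form a basis of each $\Lambda_z$. So their determinant is $t^lv(z,t)$, with $v$ polynomial in $t$ and $v(\cdot,0)$ nowhere zero. In this frame, $a$ is meromorphic and $b$ is holomorphic near $t=0$, and $b(z,0)=B_0$.

We now solve
\[
u_{\zb}+b\,(I+u)-(I+u)B=0
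\]
for a constant matrix $B$ and a matrix function $u\in H^2(M)$ of mean zero. At $t=0$ we have the solution $(0,B_0)$. The linearization there is $(u,C)\mapsto u_{\zb}+[B_0,u]-C$, an isomorphism onto $H^1(M)$ by non-resonance. The implicit function theorem gives a solution holomorphic in $t$. By the equation, it is holomorphic with values in every $H^k(M)$.

After the further gauge $I+u$ we have $b=B(t)$, whose eigenvalues are non-resonant for small $t$. Flatness reads $a_{\zb}+[B,a]=0$. By (B4), $a=A(t)$ is constant and commutes with $B$. The same argument proves (1).

For (2), work in this gauge, so that $\Lambda_0$ is maximal. If a lattice $\Lambda'$ is constant, then $\Lambda'/t^k\Lambda_0$ is smoothly trivial, so $\Lambda'$ is maximal. Conversely, let $\Lambda'$ be maximal. Then $\Lambda'/t^k\Lambda_0$ is a degree zero subbundle of the semistable bundle $t^{-k}\Lambda_0/t^k\Lambda_0$, on which $B$ acts with the eigenvalues of $B_0$. Choose a frame of the subbundle as in (B3), with eigenvalues which are non-resonant together with those of $B_0$. By (B4) the inclusion is a constant matrix in this frame.
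\end{proof}

We call $g$ a \emph{normal gauge}. With $g_0=g(0,t)$ we have
\begin{equation}\label{eq-Phi}
\Phi=g_0\,e^{zA+\zb B}\,g^{-1}.
\end{equation}
Replacing $(z,t)$ by $(\zb,t^{-1})$ gives a normal gauge at $t=\infty$ as well.

\subsection{The spectral curve and the Weierstrass formula}

The monodromies $\Phi(\gamma_1,t)$, $\Phi(\gamma_2,t)$ along generators of $\Pi$ commute. The \emph{spectral curve} is the normalization of the curve of triples $(t,h_1,h_2)$, where $(h_1,h_2)$ is a joint eigenvalue. It is a finite branched cover of $\C^*$, possibly disconnected.

Recall that $\sigma(u+\gamma)=\pm e^{\vartheta_\gamma(u+\gamma/2)}\sigma(u)$, with $\vartheta_\gamma$ additive in $\gamma\in\Pi$. By Legendre's relation there are unique $c_1,c_2$ with $c_1\gamma+c_2\vartheta_\gamma=\bar\gamma$ for all $\gamma\in\Pi$.

\begin{theorem}\label{thm-alg} For every loop of flat connections on $M$ the following hold.
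\begin{enumerate}
\item The spectral curve becomes a compact Riemann surface after adding finitely many points.
\item For every $k$ there is a polynomial Killing field $\zeta$ with $g^{-1}\zeta g=A+O(t^k)$.
\item There are a matrix Laurent polynomial $\xi$, a finite dimensional subquotient $Q$ of $\C^m((t))$ on which $B$ acts, and a holomorphic map $U$ from $M$ to a Grassmannian of $Q$, such that $e^{-z\xi}\Phi$ is meromorphic at $t=0$ and, outside a discrete set,
\[
e^{-z\xi}\,\Phi\,\Lambda_0=e^{c_1zB}\sigma(z+c_2B)\,U(z)\quad\text{in }Q .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The joint eigenvalues of the meromorphic matrices $A$ and $B$ are convergent Puiseux series in $t$. By \eqref{eq-Phi}, the spectral curve is therefore unbranched over a punctured neighbourhood of $0$. The same holds at $\infty$, which proves (1).

(2) Let $K(t)$ be the space of matrices commuting with both monodromies. It is the kernel of a holomorphic family of linear maps. So it agrees, outside a discrete set, with a holomorphic map from $\C^*$ to a Grassmannian. Near $0$, Theorem \ref{thm-normal}(1) identifies $K(t)$ with the commutant of the meromorphic matrices $g_0Ag_0^{-1}$ and $g_0Bg_0^{-1}$. Hence this map extends over $0$, and likewise over $\infty$, and so is rational.

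Thus there are matrix polynomials $\xi_i(t)$ which form a basis of $K(t)$ for generic $t$. The fields $\zeta_i=\Phi^{-1}\xi_i\Phi$ are parallel, doubly periodic, and holomorphic in $t\in\C^*$. They are constant in both normal gauges, so they have poles of bounded order at $0$ and $\infty$. Hence they are polynomial Killing fields. Finally, $gAg^{-1}=\sum f_i(t)\zeta_i$ for some meromorphic germs $f_i$, and it suffices to truncate the Laurent series of the $f_i$.

(3) Choose $k$ with $t^k\Lambda_0\subset g^{-1}\Lambda_0\subset t^{-k}\Lambda_0$. Set $Q=t^{-k}g_0\Lambda_0/t^kg_0\Lambda_0$, where $B$ acts by $g_0Bg_0^{-1}$. Take $\zeta$ with $C:=A-g^{-1}\zeta g=O(t^{2k})$, and put $\xi=\zeta|_{z=0}$. The matrix $C$ commutes with $A$ and $B$, so
\[
\Xi:=e^{-z\xi}\Phi=g_0\,e^{zC}e^{\zb B}g^{-1}.
\]
This is meromorphic at $t=0$, and $\Xi\Lambda_0$ defines a subspace $\tilde U(z)\subset Q$ with $\tilde U(z+\gamma)=e^{\bar\gamma B}\tilde U(z)$. It is holomorphic in $z$ because $\Xi_{\zb}=\Xi b$. The matrix $S(z)=e^{c_1zB}\sigma(z+c_2B)$ is invertible outside a discrete set, and $S(z+\gamma)$ is a scalar multiple of $e^{\bar\gamma B}S(z)$. So $U=S^{-1}\tilde U$ is doubly periodic and meromorphic, and extends to a holomorphic map on $M$.
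\end{proof}

Taking $t=\lambda$ gives Theorem \ref{intro1}. For its last assertion, let $\Phi$ and $\Phi'$ have the same data. Then $\Phi^{-1}\Phi'$ is holomorphic at $\lambda=0$, and at $\infty$ since both are real on $|\lambda|=1$. So it equals its value $I$ at $\lambda=1$.

\begin{corollary}\label{cor-ft}
Suppose $a=t^{-1}a_{-1}+a_0$. There is a polynomial Killing field $\zeta=t^{-1}a_{-1}+O(1)$ if and only if $\Lambda_0/t\Lambda_0$ is semistable. In this case $a_{-1}$ has constant rank.

In particular, a Willmore torus is of finite type if and only if $V$ and $V^\perp$ are semistable.
\end{corollary}
\begin{proof}
If $\Lambda_0/t\Lambda_0$ is semistable, take $\Lambda=\Lambda_0$ in Theorem \ref{thm-normal}. Then $g^{\pm1}$ are holomorphic at $0$, so $gAg^{-1}=a+O(1)$, and Theorem \ref{thm-alg}(2) gives $\zeta$. Conversely, $\nabla-\zeta\,\dd z$ is flat and regular at $t=0$, and $t\zeta$ is parallel for it. So $\Lambda_0/t\Lambda_0$ has a holomorphic connection for which $a_{-1}$ is parallel. Now use (B2).
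\end{proof}

\subsection{Osculating lattices}

For a lattice $\Lambda$, the operator $\partial$ taken modulo $\Lambda$ is a holomorphic bundle map. So we obtain lattices $\Lambda^{(0)}=\Lambda$ and $\Lambda^{(j+1)}=\Lambda^{(j)}+\partial\Lambda^{(j)}$. Put $E_j=\Lambda^{(j)}/\Lambda^{(j-1)}$ for $j\geq1$. Then $\partial$ induces generically surjective holomorphic maps $E_j\to E_{j+1}$. We define
\[
\delta=\lim_{j\to\infty}\operatorname{rank}E_j=\lim_{j\to\infty}\tfrac1j\operatorname{rank}(\Lambda^{(j)}/\Lambda).
\]
This does not depend on $\Lambda$, since the construction respects inclusions and commutes with $t$.

In a normal gauge, write $\C^m((t))=\VV_1\oplus\VV_2$. Here $\VV_1$ is the sum of the generalized eigenspaces of $A$ for the eigenvalues which are unbounded as $t\to0$, and $\VV_2$ is that for the bounded ones. By the Cayley--Hamilton theorem, commuting matrices with bounded eigenvalues preserve some finitely generated $\C[[t]]$-module of full rank. Choose such modules $R\subset\VV_1$, preserved by $A^{-1}$ and $B$, and $R'\subset\VV_2$, preserved by $A$ and $B$. Then
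\begin{equation}\label{eq-R}
(R\oplus R')^{(j)}=A^jR\oplus R',\qquad\bigcup_jA^jR=\VV_1,\qquad\delta=\dim AR/R .
\end{equation}

\begin{lemma}\label{lem-osc} Let $\Lambda$ be a lattice.
\begin{enumerate}
\item If $\operatorname{rank}E_1=\delta$, then $\deg E_1\leq\deg E_2\leq\cdots\leq0$.
\item If all $E_j$ are semistable, then $\Lambda$ is maximal.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The maps $E_j\to E_{j+1}$ are generically bijective, so the degrees do not decrease. A positive degree would give $\deg\Lambda^{(j)}\to\infty$, contrary to Lemma \ref{lem-bound}.

(2) Choose $k$ with $t^k(R\oplus R')\subset\Lambda\subset t^{-k}(R\oplus R')$. The families $\Lambda^{(j)}\cap\VV_2$ increase and lie in $t^{-k}R'$. So they are eventually equal to one family $F$, which is $\partial$-invariant. Then $F/t^kR'$ has a holomorphic connection, hence degree zero. By Theorem \ref{thm-normal}(2), the lattice $t^{-k}R\oplus t^kR'$ is maximal, and therefore so is $\Lambda'=t^{-k}R\oplus F$.

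For large $j$ we have $t^{-k}R\subset\Lambda^{(j)}$ by \eqref{eq-R}, and hence $\Lambda\subset\Lambda'\subset\Lambda^{(j)}$. Since $\Lambda^{(j)}/\Lambda$ is semistable, $\deg\Lambda'\leq\deg\Lambda$.
\end{proof}

\section{The three classes of Willmore tori in $\SSS^{n+2}$}

We first express adjoint transforms as modifications of lattices. The lattices are defined on all of $M$, even where the transformed surfaces are singular.

\subsection{The lattice of a Willmore surface}

Let $y$ be a Willmore surface and put $t=\lambda^2$. The connection $\nabla_\lambda$ preserves
\[
\VV(y)=V((t))\oplus\lambda V^\perp((t)).
\]
If $y$ is defined on $M$, the identification $v+\lambda\psi\mapsto v+\psi$ turns it into a loop of flat connections in the parameter $t$. From now on, lattices and $\delta$ refer to this loop.

The inner product is parallel and takes values in $\C((t))$. Let $\la\,,\ra_0$ be its constant term. The annihilator $\Lambda^*$ of a lattice for $\la\,,\ra_0$ is again a lattice. Set
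\[
\Lambda_+=V[[t]]\oplus\lambda V^\perp[[t]],\quad\Lambda_-=tV[[t]]\oplus\lambda V^\perp[[t]],\quad\Lambda(y)=\mathrm{Span}\{Y,Y_{\zb}\}+\Lambda_- .
\]
By \eqref{eq-str} these are preserved by $\bar\partial$, and $\Lambda=\Lambda(y)$ satisfies
\begin{equation}\label{eq-flag}
\begin{gathered}
\Lambda^*=\Lambda,\qquad\Lambda_+=\Lambda^{(1)},\qquad\Lambda_-=\Lambda_+^*\supset t\Lambda_+,\\
\partial\Lambda_-\subset\Lambda,\qquad t\partial\Lambda_+\subset\Lambda_- .
\end{gathered}
\end{equation}
The bundles $P=\Lambda/\Lambda_-$ and $E_1=\Lambda_+/\Lambda$ are dual of rank two, and $\partial:P\to E_1$ is bijective. In particular $\delta\leq2$. The operator $t\partial^3$ induces a holomorphic endomorphism $\Psi$ of $P$, namely
\begin{equation}\label{eq-Psi}
\begin{aligned}
\Psi Y&=2\la\kappa,D_{\zb}\kappa\ra Y-2\la\kappa,\kappa\ra Y_{\zb},\\
\Psi Y_{\zb}&=2\la D_{\zb}\kappa,D_{\zb}\kappa\ra Y-2\la\kappa,D_{\zb}\kappa\ra Y_{\zb}.
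\end{aligned}
\end{equation}
So $\operatorname{tr}\Psi=0$ and $\det\Psi=-4\Theta$.

For the rest of this section, fix a Willmore torus $y:M\to\SSS^{n+2}$.

\begin{definition}
A lattice $\Lambda$ is a \emph{Willmore lattice} with surface $y'$ if $y'$ is a conformal Willmore immersion of an open dense subset of $M$, and on this subset there is an orthogonal gauge, a Laurent polynomial in $\lambda$, which carries $\nabla_\lambda$, $\VV(y)$ and $\Lambda$ to the connection of $y'$, $\VV(y')$ and $\Lambda(y')$.
\end{definition}

For a Willmore lattice put $\Lambda_+=\Lambda^{(1)}$ and $\Lambda_-=\Lambda_+^*$. Then \eqref{eq-flag} holds on $M$ by continuity. So $P$ and $\Psi$ are defined on $M$, and $\partial:P\to E_1=P^*$ is generically bijective.

\begin{lemma}\label{lem-ft}
If $\Lambda_+$ and $\Lambda_-$ are maximal, then $y'$ is of finite type.
\end{lemma}
\begin{proof}
Both are constant in a normal gauge, so they are preserved by $\partial-gAg^{-1}$. By Theorem \ref{thm-alg}(2), they are preserved by $\partial-\zeta$ for some polynomial Killing field $\zeta$. Extend $\zeta$ linearly over $\C((\lambda))$ and transfer it to $y'$ by the gauge. There $\partial-\zeta$ preserves $\Lambda_+\oplus\lambda^{-1}\Lambda_-=\C^{n+4}[[\lambda]]$. This says that $\zeta=\lambda^{-1}\beta_z+O(1)$ for $y'$.
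\end{proof}

\subsection{Adjoint transforms of lattices}

\begin{lemma}\label{lem-step}
Assume $\delta>0$. Let $\Lambda$ be a Willmore lattice with surface $y'$, and let $\ell\subset P$ be a $\Psi$-invariant holomorphic line subbundle. Let $\Delta^*\subset\Lambda$ be the preimage of $\ell$, and $\Delta$ its annihilator.
\begin{enumerate}
\item $\Delta=\Lambda+\partial\Delta^*$.
\item $\Delta/\Delta^*$ is the sum of two mutually dual isotropic line bundles $\Lambda/\Delta^*$ and $\hat\Lambda/\Delta^*$. In particular, $\deg\hat\Lambda=\deg\Lambda-2\deg(P/\ell)$.
\item $\hat\Lambda$ is a Willmore lattice whose surface is an adjoint transform of $y'$, and $\Lambda$ arises from $\hat\Lambda$ by the same construction.
\end{enumerate}
\end{lemma}
\begin{proof}
The rank two bundle $\Delta/\Delta^*$ is killed by $t$. It carries the non-degenerate holomorphic form $\la\,,\ra_0$, for which $\Lambda/\Delta^*$ is isotropic. The other isotropic line defines $\hat\Lambda$, and (2) follows.

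For the rest, use the frame of $y'$. The line spanned by $Y$ is not holomorphic on any open set. So on an open dense set, $\ell$ is spanned by $\bar Z=Y_{\zb}+\frac{\bar\mu}2Y$ for some $\mu$. By \eqref{eq-adj}, holomorphicity of $\ell$ means $\theta=0$. By \eqref{eq-Psi},
\[
\Psi\bar Z=2\la\eta,\eta\ra Y-2\la\eta,\kappa\ra\bar Z ,
\]
so invariance means $\la\eta,\eta\ra=0$. Thus $[\hat Y]$ is an adjoint transform. We have
\[
\Lambda=\Delta^*+\C Y,\qquad\hat\Lambda=\Delta^*+\C\hat Y,
\]
and (1) follows from the formula for $\bar Z_z$.

If $\rho$ and $\eta$ both vanished on an open set, \eqref{eq-adj} would give $\partial\hat\Lambda\subset\hat\Lambda$ there. By holomorphicity this would hold on $M$, contradicting $\delta>0$. So $[\hat Y]$ is immersed on an open dense set.

By Theorem \ref{thm-Ma}, Lemma \ref{lem-G} applies to both surfaces with the same plane $L$, giving gauges $G$ and $\hat G$. They map the two spaces $\VV$ onto $L((t))\oplus\lambda L^\perp((t))$, and
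\[
G\Delta^*=tL[[t]]\oplus\lambda L^\perp[[t]].
\]
The right side is symmetric in the two surfaces. So $\hat G$ maps $\Lambda([\hat Y])$ to $G\Delta^*+\C\hat Y=G\hat\Lambda$. The gauge $\hat G^{-1}G$ and this symmetry give (3).
\end{proof}

\begin{definition}\label{def-split}
The adjoint pair in Lemma \ref{lem-step} is \emph{split} if the parallel decomposition $\VV_1\oplus\VV_2$ is orthogonal and $\Delta=\Delta_1\oplus\Delta_2$ with $\Delta_i\subset\VV_i$, where each $\Delta_i/\Delta_i^*$ is a line bundle, $\Delta_1$ is constant in a normal gauge, and the osculating sequence of $\Delta_2$ is finite. Here $\Delta_i^*$ is the annihilator in $\VV_i$.
\end{definition}

For comparison, a harmonic map $x$ into a sphere or a hyperbolic space has the lattice $\C x[[t]]\oplus\lambda x^\perp[[t]]$, whose quotient by its annihilator is the line bundle $\C x$.

\subsection{The classification}

\begin{theorem}\label{thm-class} Let $y:M\to\SSS^{n+2}$ be a Willmore torus.
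\begin{enumerate}
\item $\delta=0$ if and only if $y$ has finite uniton number.
\item If $\delta=2$, then $y$ is obtained from a Willmore surface of finite type by finitely many adjoint transforms.
\item If $\delta=1$, then $y$ is obtained from a member of a split pair by finitely many adjoint transforms.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) If $\delta=0$, then $\VV_1=0$ by \eqref{eq-R}, so $A$ and $B$ preserve $R'$. By \eqref{eq-Phi}, $\Phi$ has a pole of bounded order at $\lambda=0$, and by reality also at $\infty$. Conversely, if $y$ has finite uniton number, then for each section $v$ the derivatives $\partial^jv=\Phi^{-1}\partial_z^j(\Phi v)$ have poles of bounded order. So $\delta=0$.

For (2) and (3), let $\mathcal F$ be the set of lattices obtained from $\Lambda(y)$ by applying Lemma \ref{lem-step} finitely many times. Every step is reversible.

(2) For each $\Lambda\in\mathcal F$, Lemma \ref{lem-osc}(1) gives
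\[
-\deg E_1=\deg P\leq\deg E_1\leq\deg E_2\leq\cdots\leq0 .
\]
So all these degrees vanish, and all the maps $P\to E_1\to E_2\to\cdots$ are isomorphisms. By Lemma \ref{lem-bound} we can choose $\Lambda$ of largest degree in $\mathcal F$. A line subbundle $\ell\subset P$ of positive degree would be $\Psi$-invariant, since $\mathrm{Hom}(\ell,P/\ell)=0$, and would give $\deg\hat\Lambda>\deg\Lambda$. Hence $P$ and all $E_j$ are semistable. By Lemma \ref{lem-osc}(2), $\Lambda$ is maximal. So are $\Lambda_\pm$, which have the same degree, and Lemma \ref{lem-ft} applies.

(3) Work in a normal gauge. The adjoints $A^*$, $B^*$ for the inner product are parallel, so they are constant and commute with $A$ and $B$. Since the monodromy is orthogonal,
\[
\exp\big(\gamma(A+A^*)+\bar\gamma(B+B^*)\big)=I\qquad(\gamma\in\Pi).
\]
Hence the eigenvalues of $A+A^*$ lie in a discrete set and are constant. So $A$ and $A^*$ define the same decomposition $\VV_1\oplus\VV_2$, which is therefore orthogonal.

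Put $\tau=A^{-1}|_{\VV_1}$ and $R_i=A^iR$ for $i\in\mathbb Z$. The powers of $\tau$ tend to zero $t$-adically, and $\dim R/\tau R=\delta=1$. So $R$ is a free $\C[[\tau]]$-module of rank one. The operator $\tau^*$ commutes with $\tau$ and has bounded eigenvalues, so it lies in $\C[[\tau]]$. Therefore the annihilator $R_i^*$ in $\VV_1$ is $\tau$-invariant. It follows that $R_i^*=R_{c-i}$ for a fixed integer $c$.

Say that a vector has \emph{order} at most $i$ if its $\VV_1$-component lies in $R_i$. The order of a section or of a lattice is the largest order of its vectors. The operator $\partial=\partial_z+A$ raises the order of a section by exactly one, and $t$ lowers it by $\dim\VV_1$. A self-dual lattice of order $i$ contains $R_i^*$, so $c-i\leq i$. Hence we can choose $\Lambda\in\mathcal F$ of least order $i$.

By \eqref{eq-flag}, $\Lambda_-$ has order at most $i-1$. So projection gives a non-zero holomorphic map $P\to R_i/R_{i-1}$. Let $\ell$ be its kernel. The operator $t\partial^3$ changes all orders by the same amount, which is not positive because it preserves $\Lambda$. Thus $\ell$ is $\Psi$-invariant.

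Apply Lemma \ref{lem-step} to $\ell$. Then $\Delta^*$ has order at most $i-1$, and $\Delta=\Lambda+\partial\Delta^*$ has order $i$. By the choice of $i$, the lattice $\hat\Lambda$ also has order $i$. So at a generic point, the projection
\[
\pi:\Delta/\Delta^*\to R_i/R_{i-1}
\]
is non-zero on both isotropic lines.

Dually, $R_i^*\subset\Delta^*$ and $R_{i-1}^*\subset\Delta$. Take $v\in R_{i-1}^*\setminus R_i^*$. The functional $\la v,\cdot\ra_0$ on $\Delta/\Delta^*$ has the same kernel as $\pi$, so the class of $v$ is not isotropic. Hence $\pi(v)\neq0$, and $v$ has order exactly $i$. This gives $R_{i-1}^*=R_i$.

So $R_i\subset\Delta$, and $\Delta=R_i\oplus\Delta_2$ with $\Delta_2=\Delta\cap\VV_2$. Then $\Delta^*=R_{i-1}\oplus\Delta_2^*$, and both quotients are line bundles. The osculating sequence of $\Delta_2$ stays in some $t^{-k}R'$, so it is finite.
\end{proof}

\subsection{Willmore tori of finite type}

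\begin{theorem}\label{thm-ft}
A Willmore torus in $\SSS^{n+2}$ is of finite type if it is S-Willmore with $\delta>0$, or if $\Theta\not\equiv0$.
\end{theorem}
\begin{proof}
Let $\Lambda=\Lambda(y)$. Suppose first that $y$ is S-Willmore and $\delta>0$. The bundle $E_2$ is generically spanned by $\lambda^{-1}\kappa$ and $\lambda^{-1}D_{\zb}\kappa$, so it has rank one and $\delta=1$. The line $\ell=\ker(\partial^2:P\to E_2)$ is killed by $\Psi$. For this line we have $\eta=0$ in Lemma \ref{lem-step}, and so $\rho\not\equiv0$.

By \eqref{eq-adj}, $\Delta^{(1)}=\Lambda_+$, and $\partial$ maps both isotropic lines of $\Delta/\Delta^*$ non-trivially to the line bundle $\Lambda_+/\Delta$. These lines have opposite degrees, so $\deg(\Lambda_+/\Delta)\geq0$. Now apply Lemma \ref{lem-osc} to $\Delta$. All its osculating quotients are line bundles of degree zero, so $\Delta$ and $\Lambda_+$ are maximal. So is $\Lambda_-$, since $\Lambda_+/\Lambda_-$ is self-dual. Lemma \ref{lem-ft} completes this case.

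Now let $\Theta\not\equiv0$. The holomorphic function $\det\Psi$ is constant, so $\Psi$ is invertible. Since $\Psi^j$ factors through $E_{3j}$, we have $\delta=2$.

We claim that $\Psi\not\equiv0$ for every Willmore lattice. Otherwise $t\partial^3$ would be nilpotent on the three quotients of the flag $t\Lambda_+\subset\Lambda_-\subset\Lambda\subset\Lambda_+$ of that lattice, since it acts on them by cyclic permutations of one composition. Its powers would then tend to zero $t$-adically on all sections. This contradicts the invertibility of $\Psi$ for $y$.

By the proof of Theorem \ref{thm-class}(2), $\Lambda(y)$ is obtained from a maximal Willmore lattice by finitely many steps, and $\deg P=0$ throughout. It remains to see that each step preserves maximality. For a maximal lattice, $P$ is semistable, since a subbundle of positive degree would define a lattice of larger degree. A $\Psi$-invariant line is the kernel of $\Psi-c$ for a constant $c$, because $\Psi$ is trace free and non-zero. By (B1) it has degree zero, so the step does not change the degree. Thus $\Lambda(y)$ and its lattices $\Lambda_\pm$ are maximal, and Lemma \ref{lem-ft} applies.
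\end{proof}

\section{Examples of Willmore tori of mixed type}

Let $\Pi=2\pi(\mathbb Z+i\mathbb Z)$ and $z=u+iv$. Let $x=\frac1{\sqrt2}(\cos u,\sin u,\cos v,\sin v)$ be the Clifford torus.

\begin{proposition}\label{prop-ex}
Let $w:M\to\bar\C$ be a non-constant holomorphic map with no critical value on the unit circle. Then
\[
y^\pm=\frac1{1+|w|^2}\left(2w,\ \pm(1-|w|^2)x\right)
\]
are congruent Willmore immersions of $M$ into $\SSS^5$, and each is the only adjoint transform of the other. They are neither of finite type nor of finite uniton number. They have $\delta=1$ and form a split pair.
\end{proposition}
\begin{proof}
They are conformal immersions because
\[
|\dd y^\pm|^2=\frac{4|\dd w|^2+(1-|w|^2)^2|\dd x|^2}{(1+|w|^2)^2}.
\]
Where $|w|\neq1$, the map $X=(1+|w|^2,2w)/(1-|w|^2)$ is weakly conformal and harmonic into the hyperboloid $\la X,X\ra=-1$ of $\R^3_1$. The null vectors $X\pm x\in\R^3_1\oplus\R^4$ lift $y^\pm$. Since $X_{z\zb}=|X_z|^2X$ and $x_{z\zb}=-|x_z|^2x$, the bundle $V$ of $y^+$ contains $L=\mathrm{Span}\{X,x\}$.

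So there is a function $\mu$ for which $\hat Y$ is a multiple of $X-x$. Then $Z$ is a multiple of $X_z+x_z$, and the $L^\perp$-part of $\hat Y_z$ is a non-zero multiple of $X_z-x_z$. We have
\[
\la X_z\pm x_z,X_z-x_z\ra=\la X_{zz}+x_{zz},X_z-x_z\ra=0,\qquad\la X_{zz}+x_{zz},X_{zz}+x_{zz}\ra=\tfrac1{16}.
\]
Comparing with \eqref{eq-adj} gives
\begin{equation}\label{eq-ex}
\theta=\la\eta,\eta\ra=\la\eta,\kappa\ra=0,\qquad\la\kappa,\kappa\ra\neq0 ,
\end{equation}
and shows that $\eta$ vanishes exactly where $X_z$ does.

The connection $\nabla^L_\lambda$ is the direct sum of those of the harmonic maps $X$ and $x$, so it is flat. By Lemma \ref{lem-G} and continuity, $y^+$ is Willmore, and $y^-$ is an adjoint transform. Changing $\mu$ replaces $\eta$ by $\eta+c\kappa$, which by \eqref{eq-ex} is null only for $c=0$. So there is no other adjoint transform.

The space $\beta_z(V)=\mathrm{Span}\{\kappa,\eta\}$ has dimension two at generic points and one at the critical points of $w$. By Corollary \ref{cor-ft}, $y^+$ is not of finite type. For $\nabla^L_\lambda$ we compute $\partial^4x=\frac1{16}\lambda^{-2}x$, so $\delta\neq0$. Theorem \ref{thm-class} now excludes $\delta=2$ and gives the last assertion.
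\end{proof}

\begin{remark}
The proof of the Willmore property uses only that $X$ and $x$ are weakly conformal and harmonic. So one may take for $X$ the composition of $w$ with one of the isotropic minimal surfaces in $\hh^4$ of \cite[Section 5]{WW} which extend to immersed two-spheres. If no critical value of $w$ lies on the two circles at infinity, this gives immersed Willmore tori in $\SSS^7$.
\end{remark}

\section{Remarks on harmonic tori and constrained Willmore tori}

A map $\varphi:M\to GL(m,\C)$ is harmonic if and only if
\[
\dd+\tfrac12(1-\lambda^{-1})\varphi^{-1}\varphi_z\,\dd z+\tfrac12(1-\lambda)\varphi^{-1}\varphi_{\zb}\,\dd\zb
\]
is a loop of flat connections \cite{Uhlenbeck}. So Theorem \ref{thm-alg} holds for all harmonic tori in matrix groups. By Corollary \ref{cor-ft}, $\varphi$ is of finite type exactly when the bundle $E=(M\times\C^m,\ \partial_{\zb}+\frac12\varphi^{-1}\varphi_{\zb})$ is semistable.

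\begin{proof}[Proof of Theorem \ref{intro3}]
Let $\varphi$ be unitary. By \cite{Uhlenbeck}, a uniton is a holomorphic subbundle $F\subset E$ preserved by the holomorphic endomorphism $\varphi^{-1}\varphi_z$. If $p$ is the orthogonal projection to $F$, then $\varphi(p-p^\perp)$ is harmonic, and its loop is the transform of that of $\varphi$ by the gauge $p+\lambda p^\perp$. Adding the uniton $F^\perp$ reverses this, up to sign.

If $E$ is not semistable, its maximal destabilizing subbundle $F$ is a uniton by (B2). The standard lattice of the new map corresponds to $F+\lambda\Lambda_0$, which has larger degree than $\Lambda_0$. By Lemma \ref{lem-bound}, applied to the original loop, this can be repeated only finitely often. So we reach a harmonic torus with semistable $E$, which is of finite type.
\end{proof}

Finally, a constrained Willmore surface in $\SSS^{n+2}$, with a chosen Lagrange multiplier, has a family of flat connections whose $\dd z$-part is a polynomial of degree at most two in $\lambda^{-1}$ and whose $\dd\zb$-part is its conjugate \cite{BQ}. Section 3 allows poles of any order. Hence Theorem \ref{intro1} holds for all constrained Willmore tori in $\SSS^{n+2}$.

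\section{Appendix: Proof of Lemma \ref{lem-bound}}

At $t=1$, the two monodromies have commuting logarithms, so the connection is gauge equivalent on $M$ to one with constant coefficients. Hence there is a constant $c$ such that $\mathcal D=\bar\partial+c$ is invertible at $t=1$.

The operators $\mathcal D$ are elliptic and depend polynomially on $t$. By the analytic Fredholm theorem, applied in each Sobolev space, $\mathcal D^{-1}$ is meromorphic in $t$ and its Laurent coefficients preserve smooth sections. Let $q$ be the order of its pole at $0$. Then $\mathcal D$ is injective on $C^\infty(M,\C^m)((t))$, and
\[
t^q\,\Gamma(\Lambda_0)\subset\mathcal D\,\Gamma(\Lambda_0),
\]
where $\Gamma$ denotes sections with smooth coefficients.

For a lattice $\Lambda$ put $h(\Lambda)=\dim\Gamma(\Lambda)/\mathcal D\Gamma(\Lambda)$. By the inclusion above, $h(\Lambda_0)$ is the dimension of the cokernel of the elliptic operator $\mathcal D$ on $\Lambda_0/t^q\Lambda_0$, so it is finite. Clearly $h(t^k\Lambda_0)=h(\Lambda_0)$.

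Now let $t^k\Lambda_0\subset\Lambda$, and let $\mathcal D_F$ be the operator induced on $F=\Lambda/t^k\Lambda_0$. The snake lemma gives an exact sequence
\[
0\to\ker\mathcal D_F\to\frac{\Gamma(t^k\Lambda_0)}{\mathcal D\Gamma(t^k\Lambda_0)}\to\frac{\Gamma(\Lambda)}{\mathcal D\Gamma(\Lambda)}\to\operatorname{coker}\mathcal D_F\to0 .
\]
By the Riemann--Roch theorem on a torus, the index of $\mathcal D_F$ is $\deg F$. Therefore
\[
\deg\Lambda=h(\Lambda_0)-h(\Lambda)\leq h(\Lambda_0),
\]
which proves the lemma. \qed

\end{document}
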